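\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Multiple disjunction by general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Goodwillie--Klein multiple disjunction theorem for spaces of smooth embeddings, with the same estimate and in the same range of dimensions. It uses no surgery, Poincar\'e embeddings, concordance theory or Blakers--Massey theorem. A family of embeddings is deformed by slowing down the points of the source individually, one parameter at a time, and a dimension count shows that this removes the unwanted intersections.
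\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A $k$-parameter family of embeddings of a $p$-manifold $P$ in an $n$-manifold $N$ can be pushed off a $q$-dimensional submanifold if $k+p+q<n$. Goodwillie and Klein \cite{GK} extended this to several disjoint submanifolds $Q_1,\dots,Q_r$, in the form of a connectivity estimate for the cube of embedding spaces $E(P,N-Q_\bullet)$. Their theorem is the reason that embedding calculus converges in codimension at least three \cite{GW}.

The proof in \cite{GK} has three substantial inputs: a disjunction theorem for Poincar\'e embeddings \cite{GKpd}, surgery theory, and Goodwillie's disjunction theorem for concordance embeddings \cite{thesis}. The proof given here needs none of them. It uses Sard's theorem and the standard facts listed in \S\ref{conventions}.

The main result is Theorem \ref{A}. Theorems \ref{B}, \ref{C} and \ref{D} reformulate it, and Theorem \ref{E} is a consequence. All five statements are due to Goodwillie and Klein, and we keep their lettering. The new argument is in \S\S\ref{beginning}--\ref{counting}.

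\subsection{Conventions}\label{conventions}

Manifolds are smooth, and $N$ is an $n$-manifold that may be noncompact and may have boundary. A compact triad $(P;\partial_0P,\partial_1P)$ has \emph{handle dimension at most $p$} if it is obtained from a collar on $\partial_0P$ by attaching handles of index at most $p$. We take such bounds to lie between $0$ and $n$. An embedding $\partial_0P\to\partial N$ is always fixed. The space $E(P,N)$ consists of the embeddings $f$ that extend it, are transverse to $\partial N$, and satisfy $f^{-1}(\partial N)=\partial_0P$. It has the $C^\infty$ topology. Embedded triads are always of this kind.

We use the following forms of isotopy extension and of the uniqueness of collars and tubular neighborhoods \cite{Cerf,Palais}.
\begin{itemize}
\item[(E1)] If $P$ is a collar on $\partial_0P$, then $E(P,N)$ is contractible.
\item[(E2)] Let $P=A\cup Q$ be cut into two codimension zero pieces, with $\partial_0Q=Q\cap(A\cup\partial_0P)$. Restriction $E(P,N)\to E(A,N)$ is a fibration. Its fiber over $\iota$ is equivalent to $E(Q,N')$, where $N'$ is the closed complement of a thin normal disk bundle of $\iota(A)$, with corners rounded.
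\item[(E3)] For a $j$-handle $H=D^j\times D^i$, restriction $E(H,N)\to E(D^j,N)$ is a fibration. Differentiation is an equivalence from its fiber over $\iota$ to the space of normal $i$-frame fields along $\iota$ with the prescribed boundary values.
\end{itemize}
These equivalences are compatible with deleting from $N$ closed sets that miss the disk bundle in (E2), or the core and $\partial_0H$ in (E3).

A cube of spaces is \emph{$k$-cartesian} if the map from its initial space to the homotopy limit of the other spaces is $k$-connected. For $k<0$ this is no condition. A map $X\to Y$ of $r$-cubes is regarded as an $(r+1)$-cube. We use these formal properties \cite[1.6, 1.8, 1.18]{Calc2}.
\begin{itemize}
\item[(C1)] If $Y$ and $X\to Y$ are $k$-cartesian, so is $X$.
\item[(C2)] If $X$ is $k$-cartesian and $Y$ is $(k+1)$-cartesian, then $X\to Y$ is $k$-cartesian.
\item[(C3)] $X\to Y$ is $k$-cartesian if and only if, for each point of the initial space of $Y$, the cube of homotopy fibers is $k$-cartesian.
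\item[(C4)] If $X\to Y$ and $Y\to Z$ are $k$-cartesian, so is $X\to Z$.
\end{itemize}
A constant cube of positive dimension is $\infty$-cartesian.

Given $Q_1,\dots,Q_r$ of handle dimensions at most $q_1,\dots,q_r$, and a subset $S$ of $\underline r=\{1,\dots,r\}$, we write
\[
Q_S=\coprod_{i\in S}Q_i,\qquad c_i=n-q_i,\qquad \Sigma=\sum_{i=1}^r(c_i-2).
\]

\subsection{The First Main Result}

\begin{bigthm}\label{A}
Let $P,Q_1,\dots,Q_r$, with $r\ge1$, be compact triads of handle dimensions at most $p,q_1,\dots,q_r$. Suppose that the $Q_i$ are disjointly embedded in $N$, and that $\partial_0P$ is embedded in $\partial N$ away from them. Exclude the case $n=3$, $p=q_1=\dots=q_r=1$. Then the $r$-cube $S\mapsto E(P,N-Q_S)$ is $(1-p+\Sigma)$-cartesian.
\end{bigthm}

\subsection{Three Reformulations}\label{reformulations}

In the next three statements $r\ge2$, and the case $n=3$, $q_1=\dots=q_r=1$ is excluded.

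\begin{bigthm}\label{B}
If the $\partial_0Q_i$ are disjointly embedded in $\partial N$, then the cube of restriction maps $E(Q_\bullet,N)$ is $(3-n+\Sigma)$-cartesian.
\end{bigthm}

To compare this with Theorem \ref{A}, consider the cube in Theorem \ref{B} for the list $(Q_1,\dots,Q_r,P)$. It is the map of $r$-cubes
\[
E(Q_\bullet\sqcup P,N)\longrightarrow E(Q_\bullet,N),
\]
and its fibers over $\iota\in E(Q_{\underline r},N)$ form the cube $E(P,N-\iota Q_\bullet)$. By (C3), the first cube is $k$-cartesian exactly when all these cubes of fibers are. Since $(3-n+\Sigma)+(n-p-2)=1-p+\Sigma$, Theorems \ref{A} and \ref{B} are equivalent.

\begin{bigthm}\label{C}
Let $M$ be a compact triad with $\partial_0M$ embedded in $\partial N$. Let the $Q_i$ be disjoint codimension zero triads in $M-\partial_0M$, with $\partial_1Q_i=Q_i\cap\partial_1M$, and let $M_S$ be the closure of $M-Q_S$. Then $E(M_\bullet,N)$ is $(3-n+\Sigma)$-cartesian.
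\end{bigthm}

Indeed, map this cube to the constant cube $E(M_{\underline r},N)$. By (E2) the cubes of fibers are $S\mapsto E(Q_{\underline r-S},N')$. Now apply Theorem \ref{B}, (C3) and (C1).

For a closed $(n-1)$-manifold $D$, let $\mathcal I(D)$ be the classifying space of the topological groupoid of compact manifolds with boundary $D$ and their diffeomorphisms fixing $D$.

\begin{bigthm}\label{D}
Let the $Q_i$ be $n$-dimensional, with the $\partial_0Q_i$ disjointly embedded in $D$. Obtain $D_S$ from $D$ by replacing $\partial_0Q_S$ with $\partial_1Q_S$. Then the cube of gluing maps $\mathcal I(D_\bullet)$ is $(3-n+\Sigma)$-cartesian.
\end{bigthm}

By isotopy extension, the homotopy fibers over $N$ of the maps $\mathcal I(D_S)\to\mathcal I(D)$ form the cube $E(Q_\bullet,N)$. So this too follows from Theorem \ref{B}, (C3) and (C1).

\subsection{The Second Main Result}

Let $F(P,N)$ be the space of continuous maps with the prescribed values on $\partial_0P$.

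\begin{bigthm}\label{E}
Under the hypotheses of Theorem \ref{A}, the $(r+1)$-cube $E(P,N-Q_\bullet)\to F(P,N-Q_\bullet)$ is $(n-2p-1+\Sigma)$-cartesian.
\end{bigthm}

The deduction from Theorem \ref{A} is the handle-splitting argument of \cite{GK}, which has its origin in \cite{BLR}. We include it for completeness; it is not used later.

\begin{proof}[Proof, assuming Theorem \ref{A}]
Call the cube $X(P)$, and put $\kappa(j)=n-2j-1+\Sigma$. We may assume $\kappa(p)\ge0$. If $n=3$ and all $q_i=1$, the hypotheses then force $p=0$, so the excluded case of Theorem \ref{A} will not arise.

We first show that $X(H)$ is $\kappa(j)$-cartesian for a handle $H$ of index $j\le p$, in any ambient $n$-manifold. If $j=0$, the homotopy fibers of $E\to F$ are Stiefel manifolds independent of $S$, and $X(H)$ is $\infty$-cartesian. If $j>0$, cut $H$ by two parallel hyperplanes into $H_-$, a $(j-1)$-handle $H_0$, and $H_+$. Consider the square of cubes
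\[
\begin{array}{ccc}
X(H)&\longrightarrow&X(H_0\cup H_+)\\
\downarrow&&\downarrow\\
X(H_-\cup H_0)&\longrightarrow&X(H_0).
\end{array}
\]
Its $F$-part is $\infty$-cartesian. By (E2), the vertical fibers of its $E$-part form the cube
\[
E(H_+,N'-Q_{r+1}-Q_\bullet)\longrightarrow E(H_+,N'-Q_\bullet),
\]
where the $j$-handle $Q_{r+1}$ is a thickening of $H_-$. Theorem \ref{A} makes this $\kappa(j)$-cartesian, so the whole square is $\kappa(j)$-cartesian by (C3) and (C2). The cubes $X(H_0\cup H_\pm)$ consist of contractible spaces, and $X(H_0)$ is $(\kappa(j)+2)$-cartesian by induction. Apply (C2) to the right column, and then (C1) twice, to see that $X(H)$ is $\kappa(j)$-cartesian.

Now induct on the number of handles of $P$, starting from a collar. If $P=A\cup H$, each cube of fibers of $X(P)\to X(A)$ is a composite
\[
E(H,N'-Q_\bullet)\to F(H,N'-Q_\bullet)\to F(H,N-Q_\bullet).
\]
We have just treated the first map. Theorem \ref{A}, applied to embeddings of a point, shows that $N'-Q_\bullet\to N-Q_\bullet$ is $(n-p-1+\Sigma)$-cartesian. Applying $F(H,-)$ lowers this number by at most $p$. Thus both maps are $\kappa(p)$-cartesian, and (C4), (C3) and (C1) finish the proof.
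\end{proof}

\subsection{Outline}

Theorem \ref{A} reduces to the case in which all the manifolds are disks. The idea is already visible when $r=2$. We are then given a $k$-parameter family of isotopies $f_t$, where $f_0$ misses $Q_2$ and $f_1$ misses $Q_1$. We want to keep the second condition while making every $f_t$ miss $Q_2$.

Call the path $t\mapsto f_t(x)$ the \emph{track} of $x$, and replace $f_t(x)$ by $f_{t\tau(x)}(x)$ for a function $\tau\colon P\to[0,1]$. Points whose tracks meet $Q_1$ should have $\tau=1$. To avoid collisions, points whose tracks cross should have nearly equal values of $\tau$. Subject to this, we make $\tau$ vanish on as much of $P$ as possible. We succeed unless some chain of crossing tracks leads from $Q_1$ to $Q_2$. A chain with $e$ crossings is described by $k+(e+1)p+2e+2$ unknowns and $en+c_1+c_2$ equations. So there is none if $k\le1-p+\Sigma$.

For general $r$ there are $r-1$ time coordinates, as explained in \S\ref{beginning}. The reparametrization of a single coordinate is constructed in \S\ref{localization}, and this is where codimension three is needed. In \S\ref{shrinking} we apply it to each coordinate in turn, and locate the result near a compact set determined by the original family. In \S\ref{counting} a dimension count shows that this set misses $Q_r$. The passage from disks to triads is in \S\ref{end}, and the remaining low codimensions are in \S\ref{lowcodim}.

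\subsection{History of the ideas}

The closest precedent for the method is sunny collapsing, introduced by Zeeman \cite{Zeeman} and used by Hudson \cite{Hudson} and, with parameters, by Goodwillie \cite{thesis}. In \cite{thesis} the interval coordinate of a concordance is rescaled by a function on $P$, subject to constraints from points that overshadow one another. Our pointwise rescaling of time comes from that source, as does the gain of $n-p-2$ dimensions at each crossing. The singularities that arise in \cite{thesis} require a stratification of multijet spaces. We avoid them by adding a small, fast circular motion, a device familiar from convex integration \cite{Gromov}.

Separating the projections of two preimages by a cutoff function is the idea of Puppe's proof of homotopy excision \cite{tDKP}; for cubes, see \cite[2.7]{Calc2} and \cite{Munson}. Hatcher and Quinn \cite{HQ} studied the case $r=1$ of Theorem \ref{E} geometrically. General position together with the higher Blakers--Massey theorem gives Theorem \ref{A} with the weaker number $1-rp+\Sigma$ \cite[Appendix]{GKpd}, and this yields convergence when $n>2p+2$; see \cite{SV} for an exposition. The reductions in \S\ref{reformulations}, \S\ref{end} and \S\ref{lowcodim} follow \cite{GK}.

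What is new here, as far as we know, is the direct application of rescaling to multiparameter families of isotopies, its iteration in \S\ref{shrinking}, and the count in \S\ref{counting}.

\section{The Spaces}\label{spaces}

From here through \S\ref{counting}, $P=D^p$ and $\partial_0P=\partial P$. Write $E=E(P,N)$ and $I=[0,1]$.

A \emph{family} is a continuous map $f\colon B\to E$, where $B$ is a cube $I^d$. We write $f(y,x)$ for $f(y)(x)$, and call $f$ \emph{smooth} if it is smooth on $B\times P$. Approximation of families refers to the compact-open topology on maps $B\to E$. This controls derivatives in $x$, but not derivatives in $y$.

Smooth families are dense. The space of families is also locally path connected: nearby maps can be joined by geodesics, for a metric in which $\partial N$ is totally geodesic. Hence a family satisfying an open condition is homotopic, through families satisfying it, to every sufficiently close approximation.

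With the finer $C^\infty$ topology on $B\times P$, the smooth families form a Baire space. A property is \emph{generic} if it holds on a residual subset of this space. Countably many generic properties can be achieved at once by an arbitrarily small perturbation. We need only the simplest case of multijet transversality.

\begin{lem}\label{GP}
Let $\mathcal M$ be a manifold, possibly with corners. Let $\zeta_1,\dots,\zeta_v\colon\mathcal M\to B\times\Int P$ be smooth maps whose values at each point are distinct. Let $Z\subset(\Int N)^v$ be a submanifold with $\codim Z>\dim\mathcal M$. Then for generic $f$ the map $(f\zeta_1,\dots,f\zeta_v)$ misses $Z$.
\end{lem}

\begin{proof}
Cover $Z$ by countably many compact subsets $Z_0$. Cover $\mathcal M$ by countably many compact subsets $\mathcal M_0$, so small that the sets $\zeta_\mu(\mathcal M_0)$ are disjoint. The condition that the image of $\mathcal M_0$ miss $Z_0$ is open, so it suffices to show that it is dense.

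Using cutoff functions with disjoint supports in $B\times\Int P$, and flows of finitely many vector fields on $\Int N$, we can move $f$ independently and in all directions near each $\zeta_\mu(\mathcal M_0)$. This gives a deformation $f_w$ of $f=f_0$, with $w$ in a small Euclidean ball, such that $w\mapsto(f_w\zeta_\mu(\xi))_\mu$ is a submersion for all $\xi$ near $\mathcal M_0$. By Sard's theorem, for almost every $w$ the map $(f_w\zeta_\mu)_\mu$ is transverse to $Z$ on each stratum near $\mathcal M_0$. It therefore misses $Z$ there.
\end{proof}

\section{Beginning of the Main Proof}\label{beginning}

The heart of the theorem is the following case.

\begin{prop}\label{disks}
Theorem \ref{A} holds if $P=D^p$ and $Q_i=D^{q_i}$, each with its whole boundary as $\partial_0$, and if $n-p\ge3$ or $p=0$.
\end{prop}

We first restate it as a deformation problem. Write points of $I^k\times I^{r-1}$ as $(s,t)$, with $t=(t_1,\dots,t_{r-1})$.

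\begin{defn}
A family $f\colon I^k\times I^{r-1}\to E$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $f(s,t)$ misses $Q_l$ whenever $t_l=1$, for $1\le l\le r-1$;
\item[(b)] $f(s,t)$ misses $Q_r$ whenever $s\in\partial I^k$ or some $t_l$ is $0$.
\end{enumerate}
A homotopy through admissible families is called \emph{admissible}.
\end{defn}

Admissibility is an open condition.

\begin{lem}\label{restate}
Suppose that for $0\le k\le\kappa$ every admissible family is admissibly homotopic to one that misses $Q_r$ for all $(s,t)$. Then $E(P,N-Q_\bullet)$ is $\kappa$-cartesian.
\end{lem}

\begin{proof}
The spaces in the cube are the intersections of the subspaces $U_i=E(P,N-Q_i)$ of $E$. So the homotopy limit $\mathcal H$ of the punctured cube is the space of maps $\Delta^{r-1}\to E$ that take the $i$th facet into $U_i$ for each $i$.

Radial rescaling about $\mathbf 1=(1,\dots,1)$ identifies $I^{r-1}$ with $\Delta^{r-1}$. The face $t_l=1$ becomes the $l$th facet, and the union of the faces $t_l=0$ becomes the $r$th facet. Let $\mathcal H'\subset\mathcal H$ consist of the maps with image in $U_r$. Contracting $I^{r-1}$ linearly to $\mathbf 1$ deformation retracts $\mathcal H'$ onto its subspace of constant maps, which is $E(P,N-Q_{\underline r})$.

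Admissible families are exactly the maps $(I^k,\partial I^k)\to(\mathcal H,\mathcal H')$. So the hypothesis says that $(\mathcal H,\mathcal H')$ is $\kappa$-connected.
\end{proof}

We prove Proposition \ref{disks} by induction on $r$. If $r=1$ and $k\le1-p+\Sigma$, then $k+p<c_1$, and a generic family misses $Q_1$ by Lemma \ref{GP}.

Next suppose that $r\ge2$ and that some $c_i$, say $c_r$, is at most $1$. Our cube is a map between two $(r-1)$-cubes of the same kind, with ambient manifolds $N-Q_r$ and $N$. By induction both are $(1-p+\Sigma-(c_r-2))$-cartesian. This number is at least $2-p+\Sigma$, so (C2) gives the result.

We may therefore assume, through \S\ref{counting}, that
\begin{equation}\label{standing}
r\ge2,\qquad c_i\ge2\ \text{ for all }i,\qquad 0\le k\le1-p+\Sigma.
\end{equation}
In particular $n-p\ge2$, even when $p=0$.

\section{The Localization Step}\label{localization}

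Let $B=I^d$, and let $g\colon B\times I\to E$ be a family, written $g(y,a,x)$. Say that two points $(y,x)$ and $(y,x')$ of $B\times P$, with the same $y$, are \emph{related} if their tracks meet:
\[
g(y,a,x)=g(y,a',x')\quad\text{for some }a,a'\in I.
\]
This relation is closed, reflexive and symmetric. A point of $B\times\partial P$ is related only to itself. For $A\subset B\times P$, let $A^{(j)}$ be the set of points that can be reached from $A$ in $j$ steps of the relation. It is compact if $A$ is.

\begin{lem}\label{localize}
Suppose that $n-p\ge3$ or $p=0$, and let $m>d+p$. Every family $B\times I\to E$ can be approximated by smooth families $g$ with the following property.

For every compact $A\subset B\times\Int P$ and every open $W\supset A^{(m)}$, there is a smooth function $\tau\colon B\times P\to I$, equal to $1$ on $A$ and to $0$ outside $W$, such that
\begin{equation}\label{slow}
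x\longmapsto g\bigl(y,\ a(1-\lambda+\lambda\tau(y,x)),\ x\bigr)
\end{equation}
belongs to $E$ for all $y\in B$ and $a,\lambda\in I$.
\end{lem}

\begin{proof}
If $p=0$, any smooth approximation and any cutoff function will do. Assume $p>0$, and start with a smooth $g$.

\smallskip
\emph{Step 1: making the motion nowhere tangent.} Put $\beta(x)=1-|x|^2$. Since $\partial g/\partial a$ vanishes for $x\in\partial P$, the vector field $\beta^{-1}\partial g/\partial a$ along $g$ extends smoothly to $B\times I\times P$. We arrange that
\begin{itemize}
\item[(i)] $\beta^{-1}\partial g/\partial a$ is nowhere in the image of the $x$-derivative of $g$.
\end{itemize}

As $B\times I\times P$ is contractible, there is a smooth family of tubular neighborhoods $G_{y,a}\colon P\times D^{n-p}\to N$ with $G_{y,a}(x,0)=g(y,a,x)$. Regard $\mathbb C$ as a plane in $\mathbb R^{n-p}$, and for $0<\epsilon<1$ set
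\[
g'(y,a,x)=G_{y,a}\bigl(x,\ \epsilon\beta(x)e^{i\omega a}\bigr).
\]
This is a family in $E$. It tends to $g$ as $\epsilon\to0$, uniformly in $\omega$, in the topology of \S\ref{spaces}.

In the coordinates given by $G_{y,a}$, the image of the $x$-derivative of $g'$ is orthogonal to the unit vector $\nu=(0,ie^{i\omega a})$, and
\[
\partial g'/\partial a=\epsilon\omega\beta(x)\,\nu+\eta .
\]
Here $\eta$ is the value of $(dG_{y,a})^{-1}\partial G_{y,a}/\partial a$ at $(x,\epsilon\beta(x)e^{i\omega a})$. That vector field vanishes on $\partial P\times0$, so $|\eta|\le C\beta(x)$ with $C$ independent of $\epsilon$ and $\omega$. The inner product of $\beta^{-1}\partial g'/\partial a$ with $\nu$ is therefore at least $\epsilon\omega-C$. Take $\epsilon$ small, then $\omega>C/\epsilon$, and rename $g'$ as $g$.

Condition (i) is open in the $C^\infty$ topology. It implies that
\begin{equation}\label{track}
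(y,a,x)\mapsto(y,g(y,a,x))\ \text{ is an immersion on }B\times I\times\Int P.
\end{equation}

\emph{Step 2: bounding chains.} By a further perturbation, small enough to preserve (i), we arrange that
\begin{itemize}
\item[(ii)] there are no $y\in B$ and distinct $x_0,\dots,x_m\in\Int P$ such that $(y,x_{j-1})$ is related to $(y,x_j)$ for $1\le j\le m$.
\end{itemize}
Such a chain gives $m$ equations $g(y,a_j,x_{j-1})=g(y,a'_j,x_j)$. The $2m$ arguments are distinct, except that $(y,a'_j,x_j)$ may equal $(y,a_{j+1},x_j)$. Fix one of the finitely many patterns of such coincidences. The unknowns then range over a manifold of dimension at most $d+(m+1)p+2m$. The equations join the distinct arguments into disjoint paths with $m$ edges in all, so they define a diagonal of codimension $mn$. Since $m(n-p-2)\ge m>d+p$, Lemma \ref{GP} shows that (ii) is generic.

This completes the choice of $g$. Now let $A$ and $W$ be given, and put $\hat A=A^{(m)}$. This is a compact subset of $B\times\Int P$. A shortest chain from $A$ to a given point has distinct entries, so (ii) gives
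\[
\hat A^{(1)}=\hat A.
\]
Shrink $W$ around $\hat A$ so that $\overline W\subset B\times\Int P$.

\smallskip
\emph{Step 3: crossings are separated in time.} There is $\delta>0$ such that
\begin{equation}\label{gap}
\left.\begin{array}{c}(y,x)\in\overline W,\quad x'\ne x,\\ g(y,a,x)=g(y,a',x')\end{array}\right\}
\quad\Longrightarrow\quad|a-a'|\ge\delta .
\end{equation}
Otherwise there would be a convergent sequence of such crossings with $a=a'$ in the limit. Since $g(y,a)$ is injective, we would also have $x=x'\in\Int P$ in the limit. This contradicts the local injectivity of the immersion \eqref{track}.

\smallskip
\emph{Step 4: the function $\tau$.} Choose an integer $L>1/\delta$. We construct smooth functions $\rho_1,\dots,\rho_L\colon B\times P\to I$, each equal to $1$ near $\hat A$, such that
\[
\supp\rho_1\subset W,\qquad \rho_j=1\ \text{ on }(\supp\rho_{j+1})^{(1)}.
\]
Given $\rho_j$, let $K$ be the complement of the interior of $\rho_j^{-1}(1)$. It is compact and disjoint from $\hat A$. Because $\hat A^{(1)}=\hat A$, the compact set $K^{(1)}$ is also disjoint from $\hat A$. Choose $\rho_{j+1}$ with support disjoint from $K^{(1)}$.

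Set $\tau=(\rho_1+\dots+\rho_L)/L$. It equals $1$ on $A$ and is supported in $W$. If $\xi$ and $\xi'$ are related, then $\rho_{j+1}(\xi)\le\rho_j(\xi')$ for $j<L$. Summing, and using symmetry, we get
\begin{equation}\label{stair}
|\tau(\xi)-\tau(\xi')|\le1/L<\delta .
\end{equation}

It remains to check that \eqref{slow} lies in $E$. Write it as $x\mapsto g(y,\sigma(x),x)$. Near $\partial P$ the function $\sigma$ is constant, so the map agrees there with an element of $E$. It takes $\Int P$ into $\Int N$, and is an immersion there by \eqref{track}.

Suppose that distinct points $x$ and $x'$ have the same image. Then $(y,x)$ and $(y,x')$ are related. Also $\sigma(x)\ne\sigma(x')$, since each $g(y,a)$ is injective, so at least one of the two points lies in $W$. Now \eqref{gap} gives $|\sigma(x)-\sigma(x')|\ge\delta$, while \eqref{stair} gives $|\sigma(x)-\sigma(x')|<\delta$. So the map is injective, and hence an embedding.
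\end{proof}

\begin{rem}
The number $m$ depends only on dimensions, and not on $g$. This is what permits the compactness argument in the next section.
\end{rem}

\section{The Shrinking Step}\label{shrinking}

We now apply Lemma \ref{localize} to $t_1,\dots,t_{r-1}$ in turn. Each application involves perturbations and choices, but the outcome can be located in terms of the original family alone. Fix $m=k+r+p$.

Write $t_{>l}=(t_{l+1},\dots,t_{r-1})$. For $0\le l\le r-1$, put
\[
Y_l=I^k\times I^{r-1-l}\times P\times N.
\]
The \emph{$l$th trace} of a family $g\colon I^k\times I^{r-1}\to E$ is the compact set
\[
\tr_lg=\bigl\{(s,t_{>l},x,g(s,t,x))\ :\ (s,t,x)\in I^k\times I^{r-1}\times P\bigr\}\subset Y_l .
\]

For $l\ge1$, write points of $Y_{l-1}$ as $(s,a,u,x,z)$, where $a$ stands for $t_l$ and $u$ for $t_{>l}$. Given a compact set $\Lambda\subset Y_{l-1}$, let $\Lambda^\flat\subset Y_l$ be its image under forgetting $a$.

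\begin{defn}\label{tied}
A triple $(s,u,x)$ is \emph{tied to $Q_l$ by $\Lambda$} if there are points $x_0=x,x_1,\dots,x_m\in P$ and $z_0,\dots,z_m\in N$, with $z_m\in Q_l$, such that
\begin{align*}
(s,u,x_j,z_j)&\in\Lambda^\flat\quad(0\le j\le m),\\
(s,u,x_j,z_{j-1})&\in\Lambda^\flat\quad(1\le j\le m).
\end{align*}
Repetitions are allowed. Let $T_l\Lambda$ be the set of $(s,u,x,z)\in\Lambda^\flat$ such that either $(s,0,u,x,z)\in\Lambda$, or $(s,u,x)$ is tied to $Q_l$ by $\Lambda$.
\end{defn}

Thus $T_l$ keeps the position of each point at time $t_l=0$, and the whole track of each point that is tied to $Q_l$.

\begin{lem}\label{usc}
The set $T_l\Lambda$ is compact. If $O$ is an open set containing it, then $T_l\Lambda'\subset O$ for some compact neighborhood $\Lambda'$ of $\Lambda$.
\end{lem}

\begin{proof}
Each of the two alternatives defining $T_l\Lambda$ asks for a fixed finite number of points of $\Lambda$ satisfying closed conditions. This gives compactness.

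Let $\Lambda^1\supset\Lambda^2\supset\cdots$ be compact neighborhoods of $\Lambda$ with intersection $\Lambda$. Suppose that each $T_l\Lambda^i$ has a point outside $O$. Along a subsequence the same alternative holds, and all the points involved converge. The limit is a point of $T_l\Lambda$ outside $O$, a contradiction.
\end{proof}

For an admissible family $f$, define
\[
\Lambda_0=\tr_0f,\qquad\Lambda_l=T_l\Lambda_{l-1}\quad(1\le l\le r-1).
\]

\begin{lem}\label{shrink}
For every $l$ and every open set $O\supset\Lambda_l$, the family $f$ is admissibly homotopic to a family $h$ with $\tr_lh\subset O$.
\end{lem}

\begin{proof}
For $l=0$, take $h=f$. For $l\ge1$, use Lemma \ref{usc} to choose a compact neighborhood $\Lambda$ of $\Lambda_{l-1}$ with $T_l\Lambda\subset O$. By induction, $f$ is admissibly homotopic to a family $g$ whose trace $\tr_{l-1}g$ lies in the interior of $\Lambda$.

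Regard $g$ as a family on $B\times I$, with time $a=t_l$ and parameter
\[
y=(s,t_1,\dots,t_{l-1},u)\in B=I^{k+r-2}.
\]
Admissibility and the condition on the trace are open. So we may assume that $g$ has the property in Lemma \ref{localize}. Put
\begin{align*}
A&=\{(y,x): g(y,a,x)\in Q_l\text{ for some }a\in I\},\\
W&=\{(y,x): (s,u,x,g(y,a,x))\in O\text{ for all }a\in I\}.
\end{align*}
Then $A$ is a compact subset of $B\times\Int P$, and $W$ is open. If $(y,x)\in A^{(m)}$, the chain of crossing tracks from $x$ to $Q_l$ shows that $(s,u,x)$ is tied to $Q_l$ by $\Lambda$. In that case $(s,u,x,g(y,a,x))\in T_l\Lambda\subset O$ for all $a$. Hence $A^{(m)}\subset W$.

Take $\tau$ from Lemma \ref{localize}, and define a homotopy from $h_0=g$ by
\[
h_\lambda(y,a,x)=g\bigl(y,\ a(1-\lambda+\lambda\tau(y,x)),\ x\bigr).
\]
We check that it is admissible. Each point stays on its own track for the same $y$, so the conditions on the faces $s\in\partial I^k$ and $t_j\in\{0,1\}$, $j\ne l$, are preserved. The face $t_l=0$ does not move. Consider the face $t_l=1$. If $(y,x)\in A$, then $\tau(y,x)=1$, so $h_\lambda(y,1,x)=g(y,1,x)\notin Q_l$. If $(y,x)\notin A$, the whole track misses $Q_l$.

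Finally, let $h=h_1$, and consider a point $(s,u,x,h(y,a,x))$ of $\tr_lh$. If $(y,x)\in W$, it lies in $O$ by the definition of $W$. Otherwise $h(y,a,x)=g(y,0,x)$, and the point lies in $T_l\Lambda\subset O$ by the first alternative in Definition \ref{tied}.
\end{proof}

\section{The Counting Step}\label{counting}

\begin{lem}\label{count}
Assume \eqref{standing}. For a generic smooth admissible family $f$, the set $\Lambda_{r-1}\subset I^k\times P\times N$ has no point $(s,x,z)$ with $z\in Q_r$.
\end{lem}

We first unwind the definition of $\Lambda_{r-1}$ to obtain a finite configuration of points. Then we compare unknowns with equations.

\subsection{Webs}

Fix $s\in I^k$, and call $f(s,t,x)$ the \emph{value} of the point $(t,x)\in I^{r-1}\times P$.

\begin{defn}
For $0\le j\le r-1$, a \emph{$j$-web} is a finite set $V\subset I^{r-1}\times P$, with a chosen element called the \emph{root}, such that:
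\begin{itemize}
\item[(W1)] all points of $V$ have the same $t_{>j}$;
\item[(W2)] any two points of $V$ are joined by a sequence in $V$ in which consecutive points have the same $x$ or the same value;
\item[(W3)] each point other than the root either has its value in some $Q_i$, or shares its value with another point of $V$;
\item[(W4)] if $(t,x)\in V$ and $t_l\ne0$ for some $l\le j$, then $V$ contains a point $(t',x')$ with $t'_{>l}=t_{>l}$ and with value in $Q_l$.
\end{itemize}
\end{defn}

\begin{lem}\label{web}
If $(s,u,x,z)\in\Lambda_j$, then there is a $j$-web whose root $(t,x)$ has $t_{>j}=u$ and value $z$.
\end{lem}

\begin{proof}
Induct on $j$. For $j=0$, take $V=\{(u,x)\}$. Let $j\ge1$. If $(s,0,u,x,z)\in\Lambda_{j-1}$, the $(j-1)$-web for this point has $t_j=0$ throughout, so it is a $j$-web.

Otherwise $(s,u,x)$ is tied to $Q_j$ by $\Lambda_{j-1}$. Cutting out loops, we get a chain as in Definition \ref{tied}, of some length $\mu\le m$, in which $x=x_0,\dots,x_\mu$ are distinct and $z_\mu\in Q_j$. Each of the points
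\[
(s,u,x,z),\qquad(s,u,x_i,z_i)\ \ (0\le i\le\mu),\qquad(s,u,x_i,z_{i-1})\ \ (1\le i\le\mu)
\]
lifts to $\Lambda_{j-1}$, and so has a $(j-1)$-web. Let $V$ be the union of these webs, with the root of the first as its root.

Condition (W1) is clear, and (W2) holds because the chain joins all the old roots. For (W3), the roots belonging to $(x_{i-1},z_{i-1})$ and $(x_i,z_{i-1})$ are distinct and have the same value, and the root belonging to $(x_\mu,z_\mu)$ has its value in $Q_j$. This last root also gives (W4) for $l=j$. For $l<j$, condition (W4) is preserved by unions.
\end{proof}

\subsection{Unknowns and equations}

\begin{proof}[Proof of Lemma \ref{count}]
Suppose that $\Lambda_{r-1}$ has a point with $z\in Q_r$. By Lemma \ref{web} there is, for some $s$, an $(r-1)$-web $V$ whose root has its value in $Q_r$.

Every point of $V$ has $x\in\Int P$. Indeed, if one had $x\in\partial P$, then by (W2) all would have that same $x$, whereas the image of $\partial P$ misses $Q_r$. Also, by admissibility, every coordinate $t_l$ of the root is nonzero. So (W4) shows that \emph{every $Q_i$ contains a value of $V$}.

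Let $v$ be the number of points of $V$, and let $v-e$ be the number of distinct values. Let $b_i\ge1$ be the number of distinct values in $Q_i$, and let $w_i$ be the number of points with value in $Q_i$.

\smallskip
\emph{Unknowns in $P$.} Let $\alpha$ be the number of distinct $x$ that occur in $V$. Form the bipartite graph whose vertices are these $x$ and the distinct values, with one edge for each point of $V$. It is connected by (W2). So $\alpha+(v-e)-1\le v$, that is,
\begin{equation}\label{xcount}
\alpha\le e+1.
\end{equation}

\emph{Unknown times.} For $1\le l\le r$, let $V_l$ be the set of tails $(t_l,\dots,t_{r-1})$ of points of $V$. Thus $|V_1|\le v$, and $V_r$ has one element, the empty tail. For $l<r$, let $\theta_l$ be the number of elements of $V_l$ with $t_l\ne0$, and put $\theta=\sum_l\theta_l$.

Consider the surjection $V_l\to V_{l+1}$. By (W4), at most $w_l$ elements of $V_{l+1}$ have a preimage with $t_l\ne0$. Each of the others has a preimage with $t_l=0$. Therefore
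\[
|V_l|-\theta_l\ge|V_{l+1}|-w_l .
\]
Summing over $l<r$, and using $w_r\ge1$, we find
\[
\theta\le v-1+\sum_{l<r}w_l\le v+\sum_{i=1}^rw_i-2 .
\]

Now group the points of $V$ by value, recalling that the $Q_i$ are disjoint. A group of $\gamma$ points contributes $\gamma-1$ to $e$. If its value lies in some $Q_i$, it contributes $2\gamma=2(\gamma-1)+2$ to $v+\sum w_i$. If not, then $\gamma\ge2$ by (W3), and it contributes $\gamma\le2(\gamma-1)$. Hence
\begin{equation}\label{tcount}
\theta\le2e+2\sum_{i=1}^rb_i-2 .
\end{equation}

\emph{Equations.} Number the points of $V$. The \emph{type} of $V$ records which $x$ coincide, which tails coincide, which $t_l$ vanish, which values coincide, and which values lie in which $Q_i$.

Let $\mathcal M$ consist of a parameter $s$ together with a list of $v$ distinct points of $I^{r-1}\times\Int P$ having the first three of these patterns. Such a list has one coordinate in $P$ for each distinct $x$, and one coordinate in $(0,1]$ for each tail with nonzero first entry. So $\mathcal M$ is an open subset of $I^k\times(\Int P)^\alpha\times(0,1]^\theta$. It has $v$ tautological maps $\zeta_\mu$ to $I^k\times I^{r-1}\times\Int P$, whose values at each point are distinct.

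The last two patterns say that $(f\zeta_1,\dots,f\zeta_v)$ meets a submanifold $Z\subset(\Int N)^v$. This is a product of diagonals, with one factor $\Int N$ or $\Int Q_i$ for each distinct value. Its codimension is $en+\sum b_ic_i$. By \eqref{xcount}, \eqref{tcount} and \eqref{standing},
\begin{align*}
\dim\mathcal M-\codim Z&=k+\alpha p+\theta-en-\sum_ib_ic_i\\
&\le k+p-2-e(n-p-2)-\sum_ib_i(c_i-2)\\
&\le k+p-2-\Sigma\ <\ 0 .
\end{align*}

There are only countably many types, and $\mathcal M$ and $Z$ depend only on the type. By Lemma \ref{GP}, a generic $f$ realizes no type with $\dim\mathcal M<\codim Z$. For such an $f$, the web $V$ cannot exist.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disks}]
We have reduced to the situation \eqref{standing}. Given an admissible family, change it by a small admissible homotopy to a family $f$ as in Lemma \ref{count}. Then $O=I^k\times P\times(N-Q_r)$ is an open set containing $\Lambda_{r-1}$. By Lemma \ref{shrink}, $f$ is admissibly homotopic to a family $h$ with $\tr_{r-1}h\subset O$. This says that $h(s,t)$ misses $Q_r$ for all $(s,t)$. Now apply Lemma \ref{restate}.
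\end{proof}

\section{End of the Main Proof}\label{end}

We return to general triads, keeping $n$ fixed. Call a list of at least two triads \emph{$k$-good} if its cube in Theorem \ref{B} is $k$-cartesian for every $n$-manifold $N$ and all boundary data. This property does not depend on the order of the list. By \S\ref{reformulations}, the list $(Q_1,\dots,Q_r,P)$ is $k$-good if and only if $E(P,N-Q_\bullet)$ is $k$-cartesian for every $N$, all boundary data, and all disjoint embeddings of the $Q_i$.

\begin{lem}\label{handles}
Let $P$ have handle dimension at most $p$. If $(Q_1,\dots,Q_r,D^j)$ is $k$-good for every $j\le p$, then $(Q_1,\dots,Q_r,P)$ is $k$-good.
\end{lem}

\begin{proof}
Induct on the number of handles of $P$. If there are none, the cube $E(P,N-Q_\bullet)$ consists of contractible spaces by (E1).

Let $P=A\cup H$, where $H$ is a handle of index $j\le p$ and the result holds for $A$. By (E2), the cubes of fibers of
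\[
E(P,N-Q_\bullet)\to E(A,N-Q_\bullet)
\]
have the form $E(H,N'-Q_\bullet)$. By (C3) and (C1), it suffices to show that these are $k$-cartesian. By (E3) and (C3), the map
\[
E(H,N'-Q_\bullet)\to E(D^j,N'-Q_\bullet)
\]
is $\infty$-cartesian, since its cubes of fibers are equivalent to constant cubes. Its target is $k$-cartesian by hypothesis, so its source is too.
\end{proof}

We can now prove Theorem \ref{B} whenever some $q_i$, say $q_r$, satisfies $q_r\le n-3$ or $q_r=0$. Put $k=3-n+\Sigma$. Apply Lemma \ref{handles} to each entry of the list in turn. It then suffices to show that $(D^{j_1},\dots,D^{j_r})$ is $k$-good whenever $j_i\le q_i$ for all $i$. We still have $j_r\le n-3$ or $j_r=0$. So Proposition \ref{disks} applies with $P=D^{j_r}$, and gives the number
\[
1-j_r+\sum_{i<r}(n-j_i-2)=3-n+\sum_{i=1}^r(n-j_i-2)\ge k .
\]

\section{Extension to Handle Codimension $\le2$}\label{lowcodim}

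In the remaining cases of Theorem \ref{B}, we have $q_i\ge\max(1,n-2)$ for every $i$. Here there is nothing to prove.

If $n\le2$, each of the $r\ge2$ terms of $\Sigma$ is at most $n-3$, so $3-n+\Sigma\le n-3<0$. If $n\ge3$, each term is at most $0$, so $3-n+\Sigma\le0$. Equality holds only if $n=3$ and every $q_i=1$, which is the excluded case.

This proves Theorem \ref{B}, and with it Theorems \ref{A}, \ref{C}, \ref{D} and \ref{E}.

\begin{rem}
The argument shows why classical knots are a borderline case. The count in \S\ref{counting} needs only $n-p\ge2$. The strict inequality is used once, in Step 2 of Lemma \ref{localize}, to bound the length of a chain of crossing tracks. When $n-p=2$, a crossing costs no dimensions, and general position gives no such bound.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BLR} D.~Burghelea, R.~Lashof and M.~Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math.\ 473, Springer, 1975.

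\bibitem{Cerf} J.~Cerf, \emph{Topologie de certains espaces de plongements}, Bull.\ Soc.\ Math.\ France \textbf{89} (1961), 227--380.

\bibitem{tDKP} T.~tom Dieck, K.~H.~Kamps and D.~Puppe, \emph{Homotopietheorie}, Lecture Notes in Math.\ 157, Springer, 1970.

\bibitem{thesis} T.~G.~Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{86} (1990), no.~431.

\bibitem{Calc2} T.~G.~Goodwillie, \emph{Calculus II: analytic functors}, $K$-Theory \textbf{5} (1992), 295--332.

\bibitem{GKpd} T.~G.~Goodwillie and J.~R.~Klein, \emph{Multiple disjunction for spaces of Poincar\'e embeddings}, J.~Topol.\ \textbf{1} (2008), 761--803.

\bibitem{GK} T.~G.~Goodwillie and J.~R.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J.~Topol.\ \textbf{8} (2015), 651--674; arXiv:1407.6787.

\bibitem{GW} T.~G.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory: Part II}, Geom.\ Topol.\ \textbf{3} (1999), 103--118.

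\bibitem{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{HQ} A.~Hatcher and F.~Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{200} (1974), 327--344.

\bibitem{Hudson} J.~F.~P.~Hudson, \emph{Concordance, isotopy, and diffeotopy}, Ann.\ of Math.\ \textbf{91} (1970), 425--448.

\bibitem{Munson} B.~A.~Munson, \emph{A purely homotopy-theoretic proof of the Blakers--Massey theorem for $n$-cubes}, arXiv:1205.6668.

\bibitem{Palais} R.~S.~Palais, \emph{Local triviality of the restriction map for embeddings}, Comment.\ Math.\ Helv.\ \textbf{34} (1960), 305--312.

\bibitem{SV} F.~\v Sar\v cevi\'c and I.~Voli\'c, \emph{A streamlined proof of the convergence of the Taylor tower for embeddings in $\mathbb R^n$}, arXiv:1707.09201.

\bibitem{Zeeman} E.~C.~Zeeman, \emph{Unknotting combinatorial balls}, Ann.\ of Math.\ \textbf{78} (1963), 501--526.

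\end{thebibliography}
\end{document}
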